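\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\p}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\err}{\mathfrak{e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Global well-posedness for the inextensible interface problem]{Global Well-Posedness of the Immersed\\ Inextensible Interface Problem in 2D Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
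We consider a closed inextensible curve with bending energy, carried by a planar Stokes flow with arbitrary viscosity contrast. We prove that every simple initial curve of Sobolev regularity greater than $3/2$ generates a unique solution for all time, which is analytic for positive times. No smallness is assumed: the interface never touches itself, and its arc-chord constant decays at most algebraically. As time goes to infinity, either the interface converges to a steady state or its arc-chord constant tends to zero. The second alternative holds whenever the enclosed area is small enough.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Problem Formulation}

Let $\Sp=\R/2\pi\mathbb Z$. We call $X\in C^1(\Sp;\R^2)$ \emph{admissible} if it is injective, oriented counterclockwise, and $|X_s|=1$. Its image $\Gamma$ bounds a domain $\Omega$. With $\mc R$ the rotation by $\pi/2$, the tangent, outward normal and curvature are given by
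\[
\tau=X_s=(\cos\theta,\sin\theta),\qquad n=\mc R^{-1}\tau,\qquad \kappa=\theta_s,
\]
so that $\tau_s=-\kappa n$ and $n_s=\kappa\tau$. The viscosity $\mu_X$ equals a constant $\mu>0$ in $\Omega$ and $1$ outside. The velocity $u$, the pressure $p$ and the curve $X(s,t)$ satisfy
\begin{equation}\label{system}
\begin{gathered}
\dv\Sigma=0,\quad \dv u=0\quad\text{in }\R^2\setminus\Gamma,\qquad \Sigma=2\mu_X\nabla_Su-pI,\\
\jump{u}=0,\quad \jump{\Sigma n}=F,\quad X_t=u\circ X,\quad \tau\cdot\p_s(u\circ X)=0,
\end{gathered}
\end{equation}
and $u,p\to0$ at infinity. Here $\nabla_S$ is the symmetric gradient and $\jump{\cdot}$ is the interior trace minus the exterior trace. The elastic force is
\begin{equation}\label{force}
F=\Big(\kappa_{ss}+\frac12\kappa^3\Big)n+\p_s(\sigma\tau)=\p_s(\lambda\tau+\kappa_sn),\qquad \lambda=\sigma-\frac12\kappa^2 .
\end{equation}
The tension $\sigma$ is an unknown. It is the multiplier for the last condition in \eqref{system}, which expresses inextensibility.

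Testing with a divergence-free field $w$ gives
\begin{equation}\label{weak}
a(u,w):=\int_{\R^2}2\mu_X\nabla_Su:\nabla_Sw=\int_{\Sp}F\cdot(w\circ X)\,ds=-\int_{\Sp}(\lambda\tau+\kappa_sn)\cdot\p_s(w\circ X)\,ds .
\end{equation}
The area $A=|\Omega|\le\pi$ is conserved, and the choice $w=u$ yields
\begin{equation}\label{energy}
\frac{dE}{dt}=-D,\qquad E=\frac12\int_{\Sp}\kappa^2\,ds,\qquad D=a(u,u).
\end{equation}
The dissipation $D$ is comparable to $\norm{\nabla u}_{L^2(\R^2)}^2$. If $A=\pi$, then the curve is a unit circle at all times, so $E$ is constant and $u=0$. We may therefore concentrate on $A<\pi$.

\subsection{Angle Variable and Main Results}

Garc\'ia-Ju\'arez, Kuo and Mori \cite{GKM} studied \eqref{system} in terms of the periodic function $\varphi=\theta-s$. For $\mu=1$ and $\varphi_0$ in a little H\"older space $h^{1,\gamma}$, they proved that a unique solution exists for a short time and is smooth for $t>0$. Their existence time depends on the arc-chord constant, and the energy identity gives no direct control of that constant for large data. The main point of this paper is to obtain such control.

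Writing $|s-s'|$ for the distance in $\Sp$, we set
\[
\delta(s)=\inf_{s'\ne s}\frac{|X(s)-X(s')|}{|s-s'|},\qquad |X|_*=\min_s\delta(s),\qquad \mc G(X)=\int_{\Sp}\frac{ds}{\delta(s)} .
\]
Thus $|X|_*$ is the arc-chord constant and $2\pi\le\mc G\le2\pi/|X|_*$. All three quantities are continuous in the $C^1$ topology on admissible curves.

\begin{defn}\label{defsol}
Let $\gamma\in(1/2,1]$. A solution on $[0,T)$ is a family of admissible curves
$X\in C([0,T);H^{1+\gamma}(\Sp))\cap C^\infty(\Sp\times(0,T))$
which, together with some $\sigma,u,p$, satisfies \eqref{system}--\eqref{force} classically for $t>0$.
\end{defn}

The condition $X\in H^{1+\gamma}$ means that $\varphi\in H^\gamma$. The value $\gamma=1$ is the energy space, and $\gamma=1/2$ is the scaling-critical exponent. The data and solutions of \cite{GKM} fall under this definition with $\gamma=1$.

\begin{thm}[Global well-posedness]\label{main}
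Let $\mu>0$ and $\gamma\in(1/2,1]$, and let $X_0\in H^{1+\gamma}(\Sp)$ be admissible. Then \eqref{system} has a unique solution on $[0,\infty)$ with $X(0)=X_0$. It is real analytic on $\Sp\times(0,\infty)$.

Suppose that $X_0$ is not a circle. Let $t_0>0$, or $t_0\geq0$ if $\gamma=1$, and put $\Theta(t)=\mc G(X(t_0))+t-t_0$. Then for all $t\ge t_0$,
\begin{gather}
\mc G(X(t))+\int_{t_0}^t\norm{\kappa_s}_{L^2}^2\,dt'\le C\,\Theta(t),\label{main1}\\
|X(t)|_*\ge c\,\Theta(t)^{-3},\qquad \int_{t_0}^t|X(t')|_*^{-4}\,dt'\le C\,\Theta(t)^9,\label{main2}
\end{gather}
where $C,c>0$ depend only on $E(X(t_0))$, $A$ and $\mu$.
\end{thm}

The second bound in \eqref{main2} says that $|X(t)|_*\gtrsim t^{-2}$ in a time-averaged sense. The next theorem shows that no bound uniform in time is possible.

\begin{thm}[Long-time behavior]\label{longtime}
Each solution in Theorem \ref{main} satisfies exactly one of the following alternatives as $t\to\infty$:
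\begin{enumerate}
\item[(i)] $X(t)$ converges in $C^\infty(\Sp)$ to an admissible steady state;
\item[(ii)] $|X(t)|_*\to0$.
\end{enumerate}
Alternative {\rm(i)} holds if $4\pi E(X(t_0))<C_{2T}$ for some $t_0$, where $C_{2T}\approx146.628$ is the two-teardrop constant of \cite{MMR}. On the other hand, there is a universal constant $A_0>0$ such that every solution with $A<A_0$ satisfies {\rm(ii)} and
\begin{equation}\label{upper}
\int_1^\infty|X(t)|_*^3\,dt<\infty .
\end{equation}
\end{thm}

By \eqref{upper}, the power $-3$ in \eqref{main2} cannot be replaced by $-1/3$, so a bound of algebraic type is the correct one. We do not determine the optimal power. We also leave open the endpoint $\gamma=1/2$, and whether the whole trajectory converges to a self-touching curve in case (ii).

Let us describe the strategy. If two arcs of $\Gamma$ enclose a thin layer of width $h$, lubrication theory suggests an equation of the form $h_t=\frac1{12}\p_x(h^3\p_x^5h)$. This equation has the entropy identity
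\[
6\frac{d}{dt}\int\frac{dx}{h}=-\int h_{xxx}^2\,dx,
\]
and a nonnegative $H^2$ function with $\int h^{-1}<\infty$ has no zeros. We prove a counterpart of this identity for the full problem. We construct a functional $\mc S$ such that $1+\mc S$ is comparable to $\mc G$ and
\begin{equation}\label{entropy}
6\frac{d\mc S}{dt}+\frac12\norm{\kappa_s}_{L^2}^2\le C+CD\,(1+\mc S).
\end{equation}
Since $D$ is integrable in time, \eqref{main1} follows.

Three difficulties have to be overcome. First, both walls of a layer move, and several layers may collapse at once. We weight $1/h$ by the product of the arclength densities of the two walls, which makes the dangerous terms cancel by inextensibility. Second, the local entropies are defined in different frames, and they must agree closely enough to be added without loss. Third, the tension must be estimated uniformly up to contact. Its oscillation is bounded by $(D\mc G)^{1/2}$. Its mean is controlled by a rigidity statement for limits of simple curves, Lemma \ref{rigid}.

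Section \ref{sec2} contains the geometric estimates and Section \ref{sec3} those on the tension. In Section \ref{sec4} we derive a local theory from the weak formulation, which covers viscosity contrast and rough data. Theorem \ref{main} is proved in Section \ref{sec5}, and Theorem \ref{longtime} in Section \ref{sec6}.

\subsection{Historical Considerations and Related Problems}

System \eqref{system} is a standard model for planar vesicles. Its tension problem was solved in H\"older spaces in \cite{KLMR}, where the exceptional role of circles was identified, and the evolution problem was treated locally in time in \cite{GKM}. For three-dimensional vesicles, local well-posedness was shown in \cite{KL}, and the stability of local minimizers in \cite{Le}. For extensible curves we refer to the work on the Peskin problem \cite{LT,MRS}, to the global result under a geometric condition in \cite{TW}, and to \cite{Li}, which includes bending and is global near the circle.

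Two recent papers are close to our setting. Zhou \cite{Zh} treats an open inextensible filament in a planar Stokes flow. He obtains local well-posedness at nearly critical regularity, global existence for small data or below an energy threshold, and a long-time dichotomy. For general data, his result leaves open the loss of the arc-chord condition in finite time. Ohm \cite{Ohm} proves global well-posedness in the energy space for a reduced nonlocal curve evolution. We are not aware of an earlier result excluding self-contact for \eqref{system} with large data.

The entropy $\int h^{-1}$ comes from the theory of thin films \cite{BF}. Grandmont and Hillairet \cite{GH} used it to show that a damped beam, moving vertically above a flat rigid wall, cannot touch that wall. Liu \cite{Liu} recently removed the damping. The idea of testing the fluid equations with a stream function that is cubic across the layer, with the slope as boundary value, is taken from \cite{GH}. Neither paper has to deal with two free walls or with a tension.

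Our local theory rests on \cite{KPW} and on Angenent's parameter trick \cite{An}, and the convergence proof follows Simon's method \cite{Si}. Self-contact of buckled rings is classical in mechanics \cite{FKR}. The relation between curvature and position used in Lemma \ref{nosteady} appears in \cite{ACCG}.

\section{Geometric Estimates}\label{sec2}

Fix $E_0<\infty$ and $A\in(0,\pi)$. Let $\mc A$ be the set of smooth admissible curves with $\int X\,ds=0$, area $A$ and $E\le E_0$. Let $\mc K$ be its closure in $C^1$. This is a compact set. Its elements are unit-speed $H^2$ curves with $E\le E_0$, $\int\kappa=2\pi$ and signed area $A$, but they need not be injective.

Unless otherwise stated, the constants $C,c$, and those implicit in $O(\cdot)$ and $\simeq$, depend only on $E_0,A,\mu$. For $X\in\mc A$ we write
\begin{equation}\label{KN}
K=1+\norm{\kappa}_{L^\infty},\qquad N=1+\norm{\kappa_s}_{L^2},\qquad\text{so that}\quad K+\norm{\kappa^2}_{L^2}\le CN^{1/2}.
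\end{equation}
We put $\nabla^\perp\psi=\mc R^{-1}\nabla\psi=(\psi_y,-\psi_x)$. Then $n\cdot\nabla^\perp\psi=\p_s(\psi\circ X)$ on the curve.

\subsection{Boxes and a rigidity lemma}

Consider a square $Q=(-4r,4r)^2$ in some positively oriented Cartesian coordinates $(x,y)$. We call $Q$ a \emph{box} for $X$ if $X^{-1}(Q)$ consists of $m\geq1$ intervals, mapped onto the graphs over $(-4r,4r)$ of functions
\[
f_1\le\dots\le f_m,\qquad |f_j|<r,\qquad |f_j'|<1/8 .
\]
These graphs are the \emph{sheets}. We write
\[
\rho_j=(1+f_j'^2)^{1/2},\qquad h_j=f_{j+1}-f_j\quad(1\le j<m),\qquad h_0=h_m=r.
\]
Since $f_j''=\pm\rho_j^3\kappa$, we have $\norm{f_j''}_{L^2}\le C$.

\begin{lemma}\label{boxes}
Each $Y\in\mc K$ has a neighborhood $\mc U$ in $\mc K$, finitely many squares $Q_i=(-4r_i,4r_i)^2$, and nonnegative functions $\zeta_i\in C_c^\infty((-2r_i,2r_i)^2)$, with the following property. For all $X\in\mc U$, each $Q_i$ is a box for $X$, and $\sum_i\zeta_i=1$ near $X(\Sp)$.
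\end{lemma}

\begin{proof}
Let $z\in Y(\Sp)$. The set $Y^{-1}(z)$ is finite. The tangents at its points are parallel, because a transversal self-intersection would persist in the approximating injective curves. Place the origin at $z$ and the $x$-axis along the common tangent.

On small intervals around the points of $Y^{-1}(z)$ the slope is less than $1/16$, and the rest of $Y$ stays away from $z$. Hence, for small $r$, the square meets every curve $C^1$-close to $Y$ in graphs with the required bounds. The graphs of an injective curve are disjoint and therefore ordered, and the weak order passes to limits. Finally, cover $Y(\Sp)$ by finitely many of the inner squares, take a partition of unity, and shrink $\mc U$.
\end{proof}

The next lemma says that the length of a curve in $\mc K$ can always be changed by a smooth incompressible flow, even if the curve touches itself.

\begin{lemma}[Rigidity]\label{rigid}
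For each $Y\in\mc K$ there is a divergence-free $w\in C_c^\infty(\R^2;\R^2)$ with $\int\tau\cdot\p_s(w\circ Y)\,ds\ne0$.
\end{lemma}

\begin{proof}
Suppose not. Then the vector measure $w\mapsto\int Y_{ss}\cdot w(Y)\,ds$ annihilates divergence-free fields, so it equals $\nabla p$ for some $p\in BV_{\rm loc}$. The function $p$ is constant on each component of $\R^2\setminus Y(\Sp)$.

Take the boxes of Lemma \ref{boxes} and a sequence $X_l\in\mc A$ converging to $Y$. After passing to a subsequence, the order of the arcs of $X_l$ in each box does not depend on $l$. We number the sheets of $Y$ in this order.

In a box, put $k_j=(f_j'/\rho_j)'\in L^2$. Then $\p_yp=\sum_jk_j(x)\,dx\,\delta_{y=f_j(x)}$. If $p_0$ is the constant value of $p$ below the first sheet, it follows that
\[
p=p_0+\sum_jk_j(x)\mathbf 1_{\{y>f_j(x)\}} .
\]
Define $p_j=p_0+k_1+\dots+k_j$, a function of $x$. Then $p_m$ is constant. For $1\le j<m$, the function $p_j$ is constant on each component of $\{h_j>0\}$, where it is the value of $p$ between the sheets $j$ and $j+1$. Moreover,
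\begin{equation}\label{discrete}
p_{j+1}-2p_j+p_{j-1}=d_j',\qquad d_j=\frac{f_{j+1}'}{\rho_{j+1}}-\frac{f_j'}{\rho_j}\in H^1 .
\end{equation}
The function $d_j$ has the sign of $h_j'$. Since $h_j\geq0$, it vanishes on $\{h_j=0\}$, and so $d_j'=0$ almost everywhere on that set.

\emph{Step 1: $p$ attains its maximum.} Let $\bar p$ be the largest among $p_0$, $p_m$, and the values of $p_j$, $1\le j<m$, on the finitely many components of $\{h_j>0\}$ that reach an end of $(-4r,4r)$. Put $b_j=(p_j-\bar p)_+$. The integral of $d_j'$ over any other component vanishes. Hence $\int b_jd_j'\,dx=0$ for $1\le j<m$. Since $b_0=b_m=0$, summation by parts in \eqref{discrete} gives
\[
0=\sum_{j=0}^{m-1}\int(b_{j+1}-b_j)(p_{j+1}-p_j)\,dx\ge\sum_{j=0}^{m-1}\int(b_{j+1}-b_j)^2\,dx .
\]
Thus $p_j\le\bar p$ almost everywhere, for all $j$.

Every component of $\R^2\setminus Y(\Sp)$ meets one of the finitely many boxes. Therefore $p$ attains a maximum $p_*$ on a nonempty union $U$ of such components, and $p_j\le p_*$ almost everywhere in every box.

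\emph{Step 2: $U$ has no cusps.} Suppose that $1\le j<m$ and $p_j=p_*$ on a component $I$ of $\{h_j>0\}$. By \eqref{discrete}, $d_j'\le0$ on $I$. If the left endpoint of $I$ lay in $(-4r,4r)$, then $h_j=d_j=0$ there. This would give $h_j'\le0$, and hence $h_j\le0$, on $I$, which is false. The right endpoint is treated in the same way. Thus $I=(-4r,4r)$.

\emph{Step 3: $Y$ is a circle.} Say that $(s,\pm)$ \emph{faces} $U$ if there is $\varepsilon>0$ such that, for all large $l$,
\[
Y(s)\pm\xi n(s)\in U\quad\text{and}\quad X_l(s)\pm\xi n(s)\notin X_l(\Sp)\qquad\text{for }0<\xi\le\varepsilon .
\]
Here $n$ is the normal of $Y$. Suppose that $Y(s)=(x,f_j(x))$ in some box and that $\pm n$ points upward. Then the condition means exactly that $h_j(x)>0$ and that the region directly above sheet $j$ at $x$ lies in $U$. The downward case is symmetric.

By Step 2, the condition is constant along each sheet. It is therefore independent of $s\in\Sp$. For one choice of sign it holds somewhere, hence everywhere. As $k_j=p_j-p_{j-1}$ and $p_*$ is maximal, the curvature vector points to that side, or vanishes, almost everywhere. So $\kappa$ does not change sign.

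Since $\int\kappa=2\pi$, the curve $Y$ is convex and simple. Then $\kappa$ is the jump of $p$ across $Y$, which is constant. Hence $Y$ is a unit circle, contrary to $A<\pi$.
\end{proof}

By these two lemmas and compactness, $\mc K$ is covered by finitely many open sets $\mc U_\alpha$. Each comes with boxes $Q_i$ and cutoffs $\zeta_i$, $i\in\mc I_\alpha$, and with a divergence-free field $w_\alpha\in C_c^\infty$ such that
\begin{equation}\label{walpha}
\int\tau\cdot\p_s(w_\alpha\circ X)\,ds\ge1\qquad\text{for all }X\in\mc U_\alpha .
\end{equation}
We fix these objects from now on.

The $L^2$ and $C^1$ topologies agree on the compact set $\mc K$. Using bump functions of $\norm{X-Y}_{L^2}^2$, we can therefore choose a partition of unity $\omega_\alpha(X)$ on $\mc K$, subordinate to the $\mc U_\alpha$, whose members are smooth on an $L^2$-neighborhood of $\mc K$ and have bounded derivatives on $\mc K$.

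\subsection{Gap estimates}

Let $X\in\mc A\cap\mc U_\alpha$ and $i\in\mc I_\alpha$. In $Q_i$ all the $h_j$ are now positive. Let $\mu_j$ be the viscosity in the \emph{layer} $L_j=\{f_j<y<f_{j+1}\}$, $1\le j<m$. If $X(s)=(x,f_j(x))$, we set
\begin{equation}\label{qdef}
q_i(s)=\frac12\Big(\frac{\mu_j\rho_{j+1}}{h_j}+\frac{\mu_{j-1}\rho_{j-1}}{h_{j-1}}\Big)(x).
\end{equation}
The first term is omitted if $j=m$, and the second if $j=1$.

\begin{lemma}\label{gaps}
The following estimates hold.
\begin{enumerate}
\item[(a)] For $|x|\le3r$ we have $\delta(s)\simeq\min\{h_{j-1},h_j\}(x)\simeq(1+q_i(s))^{-1}$. In particular, $\int_{-3r}^{3r}h_j^{-1}dx\le C\mc G$.
\item[(b)] $|h_j'|^2\le CKh_j$ for $|x|\le3r$.
\item[(c)] $|X|_*^{-1}\le C\min\{\mc G^3,K\mc G^2\}$.
\item[(d)] Suppose that also $X\in\mc U_{\alpha'}$ and $i'\in\mc I_{\alpha'}$. If $X(s)$ lies in the supports of both $\zeta_i$ and $\zeta_{i'}$, then $|q_i(s)-q_{i'}(s)|\le CK$.
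\end{enumerate}
\end{lemma}

\begin{proof}
(a) The point with the same $x$ on a neighboring sheet is at parameter distance at least $r$. Together with $\delta\le1$, this gives the upper bound on $\delta$. For the lower bound there are three cases. A point outside the box is at distance at least $r$ from $X(s)$. On the same sheet, chords are at least half as long as arcs. A point on another sheet is at distance at least $\frac12\min\{h_{j-1},h_j\}(x)$, by the bound on the slopes.

(b) For $0<\xi\le r$, positivity gives $0<h_j(x)-|h_j'(x)|\xi+CK\xi^2$. Take $\xi=c(h_j(x)/K)^{1/2}$.

(c) Let $s$ minimize $\delta$. By (a), there are a box, a gap $h$ in it, and a point $|x_0|\le2r$ with $\varepsilon:=h(x_0)\le C|X|_*$. For $|\xi|\le r$,
\[
h(x_0+\xi)\le h(x_0+\xi)+h(x_0-\xi)\le2\varepsilon+C\min\{|\xi|^{3/2},K\xi^2\}.
\]
Integrating $1/h$ over $|\xi|\le c\varepsilon^{2/3}$ and over $|\xi|\le c(\varepsilon/K)^{1/2}$ gives $\mc G\ge c\varepsilon^{-1/3}$ and $\mc G\geq c(K\varepsilon)^{-1/2}$.

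(d) We compare the terms that belong to the same side of $\Gamma$ at $z=X(s)$. They carry the same viscosity. Both are bounded unless one of the two gaps is smaller than a fixed small constant. So assume that the small gap is $h=h_j(x)$, above $z$ in $Q_i$.

The vertical directions of the two boxes, oriented to this side, form an angle of at most $2\arctan(1/8)<1/4$. Hence the vertical ray of $Q_{i'}$ starting at $z$ first meets $\Gamma$ on the sheet $f_{j+1}$, after a distance between $h/2$ and $2h$, and inside both boxes. The points $X(s_1)$ and $X(s_2)$ hit by the two vertical rays are thus joined by an arc of length $O(h)$.

In either box, the gap divided by the density $\rho$ of the next sheet is the distance from $z$ to the tangent line at the hitting point. These two distances are $|(X(s_k)-z)\cdot n(s_k)|$, $k=1,2$, and both are comparable to $h$. They differ by $O(Kh^2)$, because $\p_s[(X-z)\cdot n]=\kappa\,(X-z)\cdot\tau=O(Kh)$ along the arc. Their reciprocals therefore differ by $O(K)$.
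\end{proof}

\subsection{Divergence-free extensions}

Given smooth functions $b_1,\dots,b_m$ of $x$, we define an interpolant $H=H[b]$ on a box. Put $H=b_1$ below the first sheet and $H=b_m$ above the last one. In $L_j$, put
\[
H=b_j+\Delta\,\chi(\eta),\qquad \Delta=b_{j+1}-b_j,\qquad \eta=\frac{y-f_j}{h_j}-\frac12,\qquad \chi(\eta)=\frac12+\frac32\eta-2\eta^3 .
\]
Since $\chi'(\pm1/2)=0$, the function $H$ is $C^1$ and piecewise smooth. On sheet $j$ we have $H=b_j$ and $\nabla H=(b_j',0)$. In $L_j$, with $h=h_j$ and $\nu=(-f_j',1)$, direct differentiation gives
\begin{equation}\label{Hformula}
\begin{gathered}
\nabla\eta=\frac{\nu+O(|h'|)}{h},\qquad |\nabla^2\eta|\le C\Big(\frac{|h'|}{h^2}+\frac{|f_j''|+|f_{j+1}''|}{h}\Big),\\
|\nabla H|\le C\Big(|b_j'|+|b_{j+1}'|+\frac{|\Delta|}{h}\Big),\\
\nabla^2H=-12\,\eta\,\Delta\,\nabla\eta\otimes\nabla\eta+\Delta\,\chi'(\eta)\nabla^2\eta+O\Big(\frac{|\Delta'|}{h}+|b_j''|+|b_{j+1}''|\Big).
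\end{gathered}
\end{equation}

\begin{lemma}[Extension]\label{extension}
Let $X\in\mc A$ and $\phi\in C^\infty(\Sp)$. There are compactly supported, divergence-free Lipschitz fields $w^\tau$ and $w^n$ such that
\begin{align*}
w^\tau\circ X&=\phi\,\tau,&\norm{\nabla w^\tau}_{L^2}&\le C\mc G^{1/2}\norm{\phi}_{H^1},\\
w^n\circ X&=\phi_s\,n,&\norm{\nabla w^n}_{L^2}&\le C|X|_*^{-3/2}\norm{\phi}_{H^2}.
\end{align*}
\end{lemma}

\begin{proof}
Choose $\alpha$ with $X\in\mc U_\alpha$. For the first field, the partition $\zeta_i\circ X$ allows us to assume that $\phi$ is supported on the part $|x|\le2r$ of a single sheet $f=f_j$. Write $\phi\tau=g(x)(1,f')$, so that $\norm{g}_{H^1}\le C\norm{\phi}_{H^1}$, and extend $g$ by zero. Let $h=h_j$ above the sheet and $h=h_{j-1}$ below it. With $\chi_0\in C_c^\infty(-1/2,1/2)$ equal to $1$ near $0$, define
\[
\psi=\chi_0\Big(\frac{y-f(x)}{h(x)}\Big)\int_x^{x+y-f(x)}g(\xi)\,d\xi .
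\]
This function is supported in $|x|\le3r$, $|y|\le 2r$, and vanishes near the other sheets. On sheet $j$ we have $\nabla^\perp\psi=g\,(1,f')$. The integral is $O(h\norm{g}_{L^\infty})$ and its gradient is $O(\norm{g}_{L^\infty})$. Hence, on the support of $\psi$,
\[
|\nabla^2\psi|\le C\norm{g}_{L^\infty}\Big(\frac1h+|f''|+|h''|\Big)+C|g'(x)|+C|g'(x+y-f(x))| .
\]
The support has height at most $h/2$ on each side of the sheet. Lemma \ref{gaps}(a) now gives the bound for $w^\tau=\nabla^\perp\psi$.

For the second field, let $b_j(x)$ be the value of $\phi$ on sheet $j$ of $Q_i$, so that $\norm{b_j}_{H^2}\le C\norm{\phi}_{H^2}$. Let $w=\nabla^\perp\sum_i\zeta_iH[b]$, where $H[b]$ is formed in $Q_i$. Then $w\cdot n=\phi_s$ and $\norm{w\cdot\tau}_{H^1(\Sp)}\le C\norm{\phi}_{H^2}$. By \eqref{Hformula} and the bound $h_j\ge c|X|_*$, we have $\norm{\nabla w}_{L^2}^2\le C|X|_*^{-3}\norm{\phi}_{H^2}^2$. Subtracting the extension of the tangential part gives $w^n$.
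\end{proof}

\section{Tension Estimates}\label{sec3}

\subsection{Solvability in Sobolev spaces}

Let $\gamma\in(1/2,1]$. To any $\varphi\in H^\gamma(\Sp)$ we associate
\[
\tau=(\cos(s+\varphi),\sin(s+\varphi)),\qquad n=\mc R^{-1}\tau,
\]
and the mean-zero primitive $X[\varphi]$ of $\tau-\frac1{2\pi}\int\tau$. These depend analytically on $\varphi$. Also $X[\varphi]\in C^1$, and multiplication by $\tau$ or $n$ is bounded on $H^{\pm1/2}(\Sp)$.

We call $\varphi$ \emph{regular} if $\int\tau=0$ and $X=X[\varphi]$ is admissible and not a circle. For regular $\varphi$ the space
\[
Z(\varphi)=\operatorname{span}\{\tau_1,\tau_2,X\cdot\tau\}\subset H^{1/2}
\]
has dimension three. Indeed, a nontrivial relation $(cX+b)\cdot\tau=0$ would make the curve a circle or a line.

Let $\mc V$ be the space of fields with $\nabla w\in L^2(\R^2)$, modulo constants. Whenever $X=X[\varphi]$ is a $C^1$ embedding, we have bounded operators from $\mc V$ to $H^{-1/2}$,
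\[
\mc Tw=\tau\cdot\p_s(w\circ X),\qquad \mc Bw=-n\cdot\p_s(w\circ X).
\]
Given $f\in H^{1/2}$, we look for $(u,p,\lambda)\in\mc V\times L^2(\R^2)\times H^{1/2}$ such that
\begin{equation}\label{saddle}
a(u,w)-\int p\,\dv w+\langle\lambda,\mc Tw\rangle=\langle f,\mc Bw\rangle\quad\text{for all }w\in\mc V,\qquad \dv u=0,\qquad \mc Tu=0 .
\end{equation}
For $f=\kappa_s=\varphi_{ss}$ this is the weak form of the fixed-time part of \eqref{system}.

We use two standard facts about the Stokes system; see \cite{Ga}. First, every $v\in H^{1/2}$ with $\int v\cdot n=0$ on a $C^1$ Jordan curve is the trace of a compactly supported divergence-free $H^1$ field. Second, by separation of variables, a homogeneous Stokes flow outside a disc tends to zero at infinity if and only if it has finite Dirichlet integral and zero mean on a large circle. Its pressure then converges at the rate $O(|z|^{-2})$. We normalize $u$ in \eqref{saddle} by this mean.

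\begin{prop}\label{solve}
There is an open set $\mc O\subset H^\gamma$, containing all regular $\varphi$, on which \eqref{saddle} is uniquely solvable. The operators
\[
M(\varphi):f\mapsto\mc Bu\in H^{-1/2},\qquad \Lambda(\varphi):f\mapsto\lambda\in H^{1/2},\qquad V(\varphi):f\mapsto\frac1{2\pi}\int u\circ X\,ds
\]
depend analytically on $\varphi\in\mc O$. The set $\mc O$ is invariant under shifts of $s$, and $M,\Lambda$ are equivariant under them.

The operator $M(\varphi)$ is symmetric, and $\langle f,M(\varphi)f\rangle=a(u,u)$. For regular $\varphi$ its kernel is $Z(\varphi)$, and
\begin{equation}\label{coercive}
\langle f,M(\varphi)f\rangle\ge c\,\dist_{H^{1/2}}(f,Z(\varphi))^2,
\end{equation}
where $c>0$ is locally uniform in regular $\varphi\in H^\gamma$.
\end{prop}

\begin{proof}
The form $a$ is coercive on $\mc V$, since $\int2|\nabla_Sw|^2=\int|\nabla w|^2+\int(\dv w)^2$. So \eqref{saddle} is an isomorphism problem as soon as $(\dv,\mc T):\mc V\to L^2\times H^{-1/2}$ is onto.

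Let $\varphi$ be regular. The divergence is onto $L^2(\R^2)$. If $\beta\in H^{-1/2}$, if $\beta\tau$ has a periodic primitive $v$, and if $\int v\cdot n=0$, then $\beta=\mc Tw$ for a divergence-free $w$. The range of $(\dv,\mc T)$ thus has finite codimension and is closed.

Suppose that $\int p\,\dv w=\langle\lambda,\mc Tw\rangle$ for all $w$. Then $p=p_0\mathbf 1_\Omega$ and $p_0n=-\p_s(\lambda\tau)$. Hence $\lambda\tau=b-p_0\mc R^{-1}X$ for a constant vector $b$, and the normal component gives $p_0X\cdot\tau=b\cdot n$. Since $\dim Z(\varphi)=3$, we get $p_0=0$, $b=0$ and $\lambda=0$. This proves surjectivity.

Let $\mc O$ be the set of $\varphi$ for which $X[\varphi]$ is a $C^1$ embedding and the operator in \eqref{saddle} is invertible. Fix $\varphi_0\in\mc O$. Whitney's extension gives a bounded linear map $\mc E$ from $C^1(\Sp;\R^2)$ to Lipschitz fields supported in a fixed ball, with $(\mc Ev)\circ X[\varphi_0]=v$. For $\varphi$ near $\varphi_0$, the map
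\[
\Phi=\mathrm{id}+\mc E(X[\varphi]-X[\varphi_0])
\]
is bi-Lipschitz and carries one curve, with its interior, onto the other.

Pull \eqref{saddle} back by $\Phi$. The bulk forms acquire coefficients that are rational in $\nabla\Phi\in L^\infty$, and the traces are taken on the fixed curve $X[\varphi_0]$. The resulting operator is analytic in $\varphi$. Hence $\mc O$ is open and the inverse is analytic. A shift of $s$ in $\varphi$ only reparametrizes and rotates the curve, which gives the equivariance.

If $u,u'$ correspond to $f,f'$, then $\langle f,Mf'\rangle=a(u,u')$. Moreover, $a(u,u)^{1/2}$ is the supremum of $\langle f,\mc Bw\rangle/a(w,w)^{1/2}$ over the space $\mc V_0=\{\dv w=0,\ \mc Tw=0\}$. Let $\varphi$ be regular. If $v_s=-\beta n$, then
\begin{equation}\label{flux}
\int v\cdot n\,ds=-\int v_s\cdot\mc R^{-1}X\,ds=\langle X\cdot\tau,\beta\rangle .
\end{equation}
Therefore $\mc B\mc V_0$ is exactly the annihilator of $Z(\varphi)$. This identifies the kernel, and the open mapping theorem gives \eqref{coercive}.

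For local uniformity, fix a closed complement of $Z(\varphi)$. The operator $M(\varphi)$ is coercive on it. For nearby regular $\tilde\varphi$, it is also a complement of $Z(\tilde\varphi)$, and $M(\tilde\varphi)$ is uniformly coercive on it by continuity.
\end{proof}

If $\varphi$ is regular and smooth and $f=\varphi_{ss}$, then equivariance shows that $\lambda$ and $\mc Bu$ are smooth. So $u\circ X$ is smooth, and $u,p$ are smooth up to $\Gamma$ from each side by regularity for the Dirichlet problem. In particular, $u$, $\sigma$ and $D$ are defined for every $X\in\mc A$.

\subsection{Estimates up to self-contact}

\begin{prop}[Tension estimate]\label{tension}
Let $X\in\mc A$, and let $\bar\sigma$ be the mean of $\sigma$. Then
\[
\norm{\sigma-\bar\sigma}_{L^2}\le C(D\mc G)^{1/2},\qquad |\bar\sigma|\le C+C(D\mc G)^{1/2}.
\]
\end{prop}

\begin{proof}
Since $F\cdot\tau=\sigma_s$, testing \eqref{weak} with the field $w^\tau$ of Lemma \ref{extension} gives
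\[
\Big|\int\sigma_s\phi\,ds\Big|\le C(D\mc G)^{1/2}\norm{\phi}_{H^1}.
\]
The first bound follows by taking for $\phi$ the mean-zero primitive of $\sigma-\bar\sigma$.

Next, test \eqref{weak} with $w_\alpha$, where $X\in\mc U_\alpha$. We have $\p_s(w_\alpha\circ X)=\nabla w_\alpha\,\tau$, and
\[
\Big|\int\kappa_s\,n\cdot\nabla w_\alpha\tau\,ds\Big|=\Big|\int\kappa\,\p_s(n\cdot\nabla w_\alpha\tau)\,ds\Big|\le C\int|\kappa|(1+|\kappa|)\,ds\le C .
\]
The term $\frac12\kappa^2$ in $\lambda$ also contributes $O(1)$. By \eqref{walpha}, we obtain $|\bar\sigma|\le C(1+D^{1/2}+\norm{\sigma-\bar\sigma}_{L^2})$.
\end{proof}

\section{Local Well-Posedness}\label{sec4}

Write $X=X[\varphi]+X_c$, where $X_c$ is the mean of $X$. Since $\tau_t=-\varphi_tn$, a non-circular solution of \eqref{system} satisfies
\begin{equation}\label{reduced}
\varphi_t=M(\varphi)\varphi_{ss},\qquad \dot X_c=V(\varphi)\varphi_{ss}.
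\end{equation}
Conversely, \eqref{reduced} and $\mc Tu=0$ imply $\tau_t=\p_s(u\circ X)$. Hence $\int\tau=0$ is preserved, $X_t=u\circ X$, and the area is constant. In particular, regular data remain regular. It suffices to solve the first equation in \eqref{reduced}.

Let $\mathbb E_0(T)$ and $\mathbb E_1(T)$ be the spaces with norms
\[
\norm{f}_{\mathbb E_0}=\norm{t^{\frac{1-\gamma}3}f}_{L^2(0,T;H^{-1/2})},\qquad
\norm{\varphi}_{\mathbb E_1}=\norm{t^{\frac{1-\gamma}3}\varphi}_{L^2(0,T;H^{5/2})}+\norm{\varphi_t}_{\mathbb E_0}.
\]
The trace space of $\mathbb E_1$ at $t=0$ is $H^\gamma$, and $\mathbb E_1\subset C([0,T];H^\gamma)$. On functions with zero trace, the embedding constant does not depend on $T$.

We use the following case of \cite[Theorem 2.1]{KPW}. Suppose that $\mathsf A:\mc O\to\mc L(H^{5/2},H^{-1/2})$ is locally Lipschitz and that $\mathsf A(\varphi_0)$ has maximal $L^2$-regularity on bounded time intervals. Then there is $T>0$ such that $\varphi_t+\mathsf A(\varphi)\varphi=0$ has a unique solution in $\mathbb E_1(T)\cap C([0,T];\mc O)$ for every initial value in an $H^\gamma$-neighborhood of $\varphi_0$. This solution is a Lipschitz function of the initial value.

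\begin{prop}\label{local}
Let $\varphi_0\in H^\gamma$ be regular. There are $T>0$ and an $H^\gamma$-neighborhood of $\varphi_0$ such that all regular data in it, with any $X_c(0)$, generate a unique solution on $[0,T)$ in the sense of Definition \ref{defsol}. This solution is analytic on $\Sp\times(0,T)$. For $0<t<T$ and every $k$, the map $\varphi(0)\mapsto\varphi(t)$ is continuous from $H^\gamma$ to $C^k$.
\end{prop}

\begin{proof}
\emph{Existence.} Let $\mathsf A(\varphi)=-M(\varphi)\p_s^2$ and $M_0=M(\varphi_0)$. By \eqref{coercive} and the finite dimension of $Z(\varphi_0)$, the operator $M_0+I:H^{1/2}\to H^{-1/2}$ is a symmetric coercive isomorphism. Give $H^{-1/2}$ the equivalent inner product $\langle(M_0+I)^{-1}\cdot,\cdot\rangle$. In this inner product, $(M_0+I)(1-\p_s^2)$ is self-adjoint and positive, with domain $H^{5/2}$.

It differs from $\mathsf A(\varphi_0)$ by $M_0+1-\p_s^2$, which is bounded from $H^{3/2}$ to $H^{-1/2}$ and so is of lower order. Hence $-\mathsf A(\varphi_0)$ generates an analytic semigroup on a Hilbert space, and it has maximal $L^2$-regularity by \cite{dS}. The theorem quoted above applies. The function $V(\varphi)\varphi_{ss}$ is integrable in time, because $(1-\gamma)/3<1/2$.

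\emph{Parabolic smoothing.} For $(b_1,b_2)$ near $(0,1)$, equivariance shows that $\psi(s,t)=\varphi(s+b_1t,b_2t)$ solves
\begin{equation}\label{param}
\psi_t-b_1\psi_s+b_2\mathsf A(\psi)\psi=0,\qquad \psi(0)=\varphi(0),
\end{equation}
and this change of variables can be reversed. The left-hand sides define a map into $\mathbb E_0\times H^\gamma$ which is analytic in $\psi\in\mathbb E_1$ and in $b_1,b_2$. At $(b_1,b_2)=(0,1)$ and at the solution $\varphi$ with datum $\varphi_0$, its derivative in $\psi$ is
\[
\psi\mapsto\big(\psi_t+\mathsf A(\varphi)\psi+(\mathsf A'(\varphi)\psi)\varphi,\ \psi(0)\big).
\]
As $T\to0$, both $\sup_{t\le T}\norm{\mathsf A(\varphi(t))-\mathsf A(\varphi_0)}$ and $\norm{\varphi}_{\mathbb E_1(T)}$ tend to zero. For small $T$, the derivative is therefore an isomorphism, by maximal regularity and a Neumann series on functions with zero trace.

By the implicit function theorem and uniqueness, $\varphi(\cdot+b_1t,b_2t)\in H^\gamma$ is analytic in $(b_1,b_2,\varphi(0))$ for each small $t>0$. Evaluation at $s$ shows that $\varphi$ is analytic in $(s,t)$. Differentiation in $b_1$ shows that every $\p_s^k\varphi(t)\in H^\gamma$ is analytic in $t$ and continuous in $\varphi(0)$. It follows that $X_c$ is analytic too. By the remark after Proposition \ref{solve}, we have a solution in the sense of Definition \ref{defsol}.

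\emph{Uniqueness.} Any such solution solves \eqref{reduced} in the class $\mathbb E_1$ when started at a time $\varepsilon>0$. It therefore agrees with the constructed solution with datum $\varphi(\varepsilon)$. Let $\varepsilon\to0$, use the Lipschitz dependence on the data, and iterate.
\end{proof}

\begin{prop}[Continuation]\label{continuation}
If a non-circular solution has maximal existence time $T^*<\infty$, then $|X(t)|_*\to0$ as $t\to T^*$.
\end{prop}

\begin{proof}
Otherwise $|X(t_l)|_*\ge c>0$ along a sequence $t_l\to T^*$. By \eqref{energy}, the functions $\varphi(t_l)$ are bounded in $H^1$ modulo $2\pi\mathbb Z$. A subsequence converges in $H^{3/4}$. Its limit is regular, since it describes an admissible curve of area $A<\pi$. Proposition \ref{local} with $\gamma=3/4$ gives a common existence time for the data $X(t_l)$, and this extends the solution past $T^*$.
\end{proof}

\section{Global Well-Posedness}\label{sec5}

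\subsection{The entropy}

For $X\in\mc A\cap\mc U_\alpha$, define
\[
\mc S_\alpha(X)=\sum_{i\in\mc I_\alpha}\int_{\Sp}\zeta_i(X(s))\,q_i(s)\,ds,\qquad\text{and put}\qquad \mc S=\sum_\alpha\omega_\alpha\mc S_\alpha\quad\text{on }\mc A .
\]
By parts (a) and (d) of Lemma \ref{gaps},
\begin{equation}\label{Scompare}
1+\mc S\simeq\mc G,\qquad |\mc S_\alpha-\mc S_{\alpha'}|\le CK\quad\text{on }\mc A\cap\mc U_\alpha\cap\mc U_{\alpha'} .
\end{equation}
Since $ds=\rho_j\,dx$ on sheet $j$, the contribution to $\mc S_\alpha$ of a box with cutoff $\zeta$ is $\sum_{j=1}^{m-1}\mu_jS_j$, where
\[
S_j=\int\frac{\zeta(x,f_j)+\zeta(x,f_{j+1})}{2}\,\frac{\rho_j\rho_{j+1}}{h_j}\,dx .
\]

Consider a smooth solution with area $A$ and $E\le E_0$. We pass to the frame of its center, replacing $X$ by $X-X_c$ and $u$ by $u(\cdot+X_c)-\dot X_c$. Then $X(t)\in\mc A$, we still have $X_t=u\circ X$, and \eqref{weak} is unchanged. Now $u\circ X$ has mean zero. The trace inequality on each sheet and Poincar\'e's inequality on a fixed ball therefore give
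\begin{equation}\label{trace}
\norm{X_t}_{L^2}=\norm{u\circ X}_{L^2}\le CD^{1/2}.
\end{equation}

We measure errors by
\[
\err=N(D\mc G)^{1/2}.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{gaps}(a),
\begin{equation}\label{negligible}
\iint_{L_j\cap\{|x|\le2r\}}\frac{K}{h_j}|\nabla u|\,dx\,dy\le CK\mc G^{1/2}D^{1/2}\le C\err .
\end{equation}
Thus, in a layer, a coefficient of $\nabla u$ of size $O(K/h)$ is harmless. By Lemma \ref{gaps}(b), this includes coefficients of size $h'^2/h^2$. The only term that cannot be estimated in this way is
\[
I_j=\iint_{L_j}\zeta\,\rho_j^2\,\frac{h_j'}{h_j^2}\,\eta\,\p_yu_1\,dx\,dy ,
\]
where $u=(u_1,u_2)$ in the coordinates of the box. We show that it appears both in the derivative of the entropy and in the weak formulation.

\subsection{Layer estimates}

Fix a box of $\mc U_\alpha$, with cutoff $\zeta$, and a time at which $X(t)\in\mc U_\alpha$. When working in $L_j$, we abbreviate $f=f_j$, $g=f_{j+1}$ and $h=h_j$. We write $\rho_f,\rho_g$ for the two densities, and $\zeta_f(x)=\zeta(x,f(x))$.

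\begin{lemma}\label{derivative}
We have $\dfrac{dS_j}{dt}=-2I_j+J_j+O(\err)$, where
\[
J_j=\frac12\int\big[(u\cdot\nabla\zeta)(x,f_j)+(u\cdot\nabla\zeta)(x,f_{j+1})\big]\frac{\rho_j\rho_{j+1}}{h_j}\,dx .
\]
\end{lemma}

\begin{proof}
Let $v_f=u_1(x,f)$, $v_g=u_1(x,g)$ and $\bar v=h^{-1}\int_f^gu_1\,dy$. Inextensibility and incompressibility give three conservation laws:
\[
\p_t\rho_f+(\rho_fv_f)'=0,\qquad \p_t\rho_g+(\rho_gv_g)'=0,\qquad \p_th+(h\bar v)'=0 .
\]
Also $\p_t\zeta_f+v_f\zeta_f'=(u\cdot\nabla\zeta)(x,f)$. Put $W=\rho_f\rho_g/h$, so that
\[
\p_tW=-\frac{\rho_g}{h}(\rho_fv_f)'-\frac{\rho_f}{h}(\rho_gv_g)'+\frac{\rho_f\rho_g}{h^2}(h\bar v)' .
\]
After one integration by parts we find
\begin{align*}
\frac d{dt}\int\zeta_fW\,dx={}&\int W\,(u\cdot\nabla\zeta)(x,f)\,dx-\int\zeta_fW\,\frac{h'}{h}\,(v_f+v_g-2\bar v)\,dx\\
&+\int W\Big[\zeta_f'\,(v_g-\bar v)+\zeta_f\frac{\rho_g'}{\rho_g}(v_f-\bar v)+\zeta_f\frac{\rho_f'}{\rho_f}(v_g-\bar v)\Big]dx .
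\end{align*}
Both $|v_f-\bar v|$ and $|v_g-\bar v|$ are at most $\int_f^g|\p_yu_1|\,dy$, and $|\rho_f'|+|\rho_g'|\le CK$. So the second line is $O(\err)$, by \eqref{negligible}.

In the first line we use
\[
v_f+v_g-2\bar v=2\int_f^g\eta\,\p_yu_1\,dy,\qquad |\zeta_f\rho_f\rho_g-\zeta\rho_f^2|\le C(h+|h'|)\quad\text{in }L_j .
\]
Since $(h+|h'|)|h'|/h^2\le CK/h$, the second term equals $-2I_j+O(\err)$. The same computation applies with the weight $\zeta(x,g)$. Averaging the two results proves the lemma.
\end{proof}

We now choose the test field
\begin{equation}\label{testfield}
w=\nabla^\perp\psi,\qquad \psi=\zeta\,H[b],\qquad b_j=\arctan f_j' .
\end{equation}
Along each sheet, $b_j$ equals $\theta$ modulo $\pi$. Hence $b_j'=\pm\rho_j\kappa$, and \eqref{KN} gives
\begin{equation}\label{bbounds}
|b_j'|\le CK,\qquad |b_j''|\le C(|\kappa_s|+\kappa^2),\qquad \norm{b_j''}_{L^2}\le CN .
\end{equation}

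\begin{lemma}\label{viscous}
The field \eqref{testfield} satisfies $a(u,w)=-12\sum_j\mu_jI_j+O(\err)$.
\end{lemma}

\begin{proof}
Below the first sheet and above the last one, $\norm{\nabla^2\psi}_{L^2}\le CN$. These regions contribute $O(\err)$.

In $L_j$, write $\rho=\rho_f$. There $\Delta=h'/\rho^2+O(h'^2)$ and $|\Delta'|\le CK$. By \eqref{Hformula} and Lemma \ref{gaps}(b),
\[
\nabla^2\psi=-12\,\zeta\,\frac{h'\eta}{\rho^2h^2}\,\nu\otimes\nu+O\Big(\frac Kh+|b_j''|+|b_{j+1}''|\Big).
\]
The remainder contributes $O(\err)$, by \eqref{negligible} and \eqref{bbounds}. Let $e=\mc R^{-1}\nu=(1,f')$, and write $\p_e=e\cdot\nabla$ and $\p_\nu=\nu\cdot\nabla$. We obtain
\begin{equation}\label{shear}
\iint_{L_j}2\nabla_Su:\nabla_Sw=-12\iint_{L_j}\zeta\,\frac{h'\eta}{\rho^2h^2}\,(e\cdot\p_\nu u+\nu\cdot\p_eu)+O(\err).
\end{equation}
We have $\p_\nu=\rho^2\p_y-f'\p_e$. Since $\dv u=0$, we also have $\p_yu_2=f'\p_yu_1-\p_eu_1$. Therefore
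\[
e\cdot\p_\nu u+\nu\cdot\p_eu=\rho^4\p_yu_1+\rho^2B\cdot\p_eu,\qquad B=\rho^{-2}(\nu-f'e)-(f',0).
\]
The term $\rho^4\p_yu_1$ produces $-12I_j$ in \eqref{shear}. It remains to show that
\[
R=\iint_{L_j}\zeta\,\frac{h'\eta}{h^2}\,B\cdot\p_eu\,dx\,dy=O(\err).
\]

The vector $B$ is a smooth function of $f'(x)$. Put $U(x,\eta)=u(x,f+(\eta+\frac12)h)$. Then $\p_xU=\p_eu+O(|h'||\nabla u|)$ and $\zeta=\zeta_f+O(h)$. Using \eqref{negligible} and $dy=h\,d\eta$, and then integrating by parts in $x$, we get
\[
R=-\int\Big(\zeta_f\frac{h'}{h}B\Big)'\cdot\Big(\int_{-1/2}^{1/2}\eta\,U\,d\eta\Big)dx+O(\err).
\]
The first factor is $O(K/h)$. Since $\eta$ has mean zero, the second is at most $\int_f^g|\p_yu|\,dy$. A last application of \eqref{negligible} completes the proof.
\end{proof}

\begin{lemma}\label{elastic}
The field \eqref{testfield} satisfies $a(u,w)=-\int\zeta(X)\,\kappa_s^2\,ds+O(N^{3/2}+\err)$.
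\end{lemma}

\begin{proof}
On sheet $j$ we have $w=(0,-\zeta b_j')+b_j\nabla^\perp\zeta$. Hence $|w|\le C(1+|\kappa|)$ there, and $\norm{\p_s(w\circ X)}_{L^2}\le CN$. Also $w\cdot n=\p_s(\zeta b_j)$ and $\p_sb_j=\kappa$, so
\[
n\cdot\p_s(w\circ X)=\p_s^2(\zeta b_j)-\kappa\,w\cdot\tau=\zeta\kappa_s+O(1+\kappa^2).
\]
Inserting this in \eqref{weak} gives
\[
\Big|a(u,w)+\int\zeta\kappa_s^2\,ds\Big|\le CN\big(\norm{1+\kappa^2}_{L^2}+\norm{\lambda}_{L^2}\big).
\]
By \eqref{KN} and Proposition \ref{tension}, the bracket is at most $C(N^{1/2}+(D\mc G)^{1/2})$.
\end{proof}

\subsection{The entropy inequality and global existence}

\begin{prop}\label{entropyprop}
Inequality \eqref{entropy} holds along every smooth solution with area $A$ and $E\le E_0$.
\end{prop}

\begin{proof}
Suppose that $X(t)\in\mc U_\alpha$. Combine Lemmas \ref{derivative}, \ref{viscous} and \ref{elastic}, so that the terms $I_j$ cancel, and sum over the boxes. Since $\sum_i\zeta_i=1$ on the curve,
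\[
6\frac{d\mc S_\alpha}{dt}+\norm{\kappa_s}_{L^2}^2=6\int_{\Sp}\sum_{i\in\mc I_\alpha}(u\cdot\nabla\zeta_i)(X(s))\,q_i(s)\,ds+O(N^{3/2}+\err).
\]
On the curve we also have $\sum_i\nabla\zeta_i=0$. At each $s$ we may thus replace $q_i$ by $q_i-q_{i_0}$, where $\zeta_{i_0}(X(s))>0$. By Lemma \ref{gaps}(d) and \eqref{trace}, the integral is $O(KD^{1/2})=O(\err)$.

Similarly, $\sum_\alpha\frac d{dt}\omega_\alpha(X)=0$, and $|\frac d{dt}\omega_\alpha(X)|\le CD^{1/2}$ by \eqref{trace}. So \eqref{Scompare} gives $\sum_\alpha\mc S_\alpha\frac d{dt}\omega_\alpha=O(KD^{1/2})$. Altogether,
\[
6\frac{d\mc S}{dt}+\norm{\kappa_s}_{L^2}^2\le CN^{3/2}+CN(D\mc G)^{1/2}.
\]
Young's inequality and \eqref{Scompare} now yield \eqref{entropy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Circles were treated after \eqref{energy}, so let $A<\pi$. Proposition \ref{local} gives a unique maximal solution on an interval $[0,T^*)$. It is analytic for positive times, because the existence time in that proposition is locally uniform in the data.

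Let $t_0\in(0,T^*)$ and take $E_0=E(X(t_0))$. By \eqref{energy}, we have $E\le E_0$ on $[t_0,T^*)$ and $\int_{t_0}^{T^*}D\,dt\le E_0$. Gronwall's inequality applied to \eqref{entropy} gives
\[
1+\mc S(t)\le e^{CE_0}\big(1+\mc S(t_0)+C(t-t_0)\big).
\]
Integrating \eqref{entropy} once more and using \eqref{Scompare}, we obtain \eqref{main1} for $t<T^*$.

Lemma \ref{gaps}(c) gives $|X(t)|_*\ge c\Theta(t)^{-3}$. By Proposition \ref{continuation}, $T^*=\infty$. The same lemma and \eqref{KN} give $|X|_*^{-4}\le CN^2\mc G^8$, which together with \eqref{main1} proves the second bound in \eqref{main2}. If $\gamma=1$, we may use $E_0=E(X_0)$ for every $t_0>0$ and then let $t_0\to0$.
\end{proof}

\section{Long-Time Behavior}\label{sec6}

\subsection{Convergence}

We use the {\L}ojasiewicz--Simon inequality in the following form \cite[Theorem 1]{FM}. Let $L$ be analytic near a critical point $x_*$ of a Hilbert space $\mathsf H$, and suppose that $L''(x_*):\mathsf H\to\mathsf H^*$ is Fredholm of index zero. Then there is $\vartheta\in(0,1/2]$ such that
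\[
|L(x)-L(x_*)|^{1-\vartheta}\le C\norm{L'(x)}_{\mathsf H^*}\qquad\text{for $x$ near $x_*$}.
\]

\begin{prop}\label{converge}
If $\limsup_{t\to\infty}|X(t)|_*>0$, then $X(t)$ converges in $C^\infty$ to an admissible steady state.
\end{prop}

\begin{proof}
We may assume that $A<\pi$. In this proof the constants may depend on the solution. Let $E_\infty=\lim_{t\to\infty}E(X(t))$.

\emph{Step 1: a steady limit point.} As in Proposition \ref{continuation}, there are times $t_l\to\infty$ at which $\varphi(t_l)$ converges in $H^{3/4}$, modulo $2\pi\mathbb Z$, to a regular $\varphi_*$. By Proposition \ref{local}, for small $t>0$ the functions $\varphi(t_l+t)$ converge in $C^\infty$, again modulo $2\pi\mathbb Z$, to the solution with datum $\varphi_*$. That solution has constant energy $E_\infty$, so its dissipation vanishes. Hence $\varphi_*$ is a smooth steady state, $E(\varphi_*)=E_\infty$, and $\p_s^2\varphi_*\in Z(\varphi_*)$.

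\emph{Step 2: a gradient inequality.} Consider the constraint map
\[
\mc C(\varphi)=\Big(\int\tau\,ds,\ \frac12\int X[\varphi]\cdot\mc R^{-1}\p_sX[\varphi]\,ds-A\Big)\in\R^3 .
\]
It is analytic on $H^{3/4}$ and vanishes along the solution. By the computation in \eqref{flux}, the components of $\mc C'(\varphi)$ form a basis of $Z(\varphi)$ when $\varphi$ is regular.

Since $E'(\varphi)=-\varphi_{ss}$, the function $L(\varphi,\xi)=E(\varphi)-\xi\cdot\mc C(\varphi)$ on $H^1\times\R^3$ has a critical point $(\varphi_*,\xi_*)$. Its Hessian is a compact perturbation of $(1-\p_s^2)\oplus I$, so the {\L}ojasiewicz--Simon inequality applies.

Suppose that $\norm{\varphi(t)-\varphi_*}_{H^1}<\varepsilon$, with $\varepsilon$ small. By \eqref{coercive}, there is $\xi$ with $\norm{L'(\varphi(t),\xi)}\le CD^{1/2}$. If $D$ is small, then $\xi$ is close to $\xi_*$, and we conclude that
\begin{equation}\label{LS}
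(E-E_\infty)^{1-\vartheta}\le CD^{1/2}.
\end{equation}
If $D$ is not small, \eqref{LS} is trivial. In the same neighborhood, the pullback used in Proposition \ref{solve} gives $\norm{\varphi_t}_{H^{-1/2}}+|\dot X_c|\le CD^{1/2}$.

\emph{Step 3: convergence.} If $E$ reaches $E_\infty$, the solution is stationary from that time on. Otherwise \eqref{LS} gives $-\frac d{dt}(E-E_\infty)^\vartheta\ge cD^{1/2}$. As long as $\varphi$ stays in the $\varepsilon$-neighborhood after a time $t_1$, it follows that
\[
\int_{t_1}^t\big(\norm{\varphi_t}_{H^{-1/2}}+|\dot X_c|\big)\,dt'\le C\big(E(X(t_1))-E_\infty\big)^\vartheta .
\]
In addition,
\[
\frac12\norm{\p_s(\varphi-\varphi_*)}_{L^2}^2=E(\varphi)-E_\infty+\langle\p_s^2\varphi_*,\varphi-\varphi_*\rangle\le E(\varphi)-E_\infty+C\norm{\varphi-\varphi_*}_{H^{-1/2}} .
\]
By Step 1, after adding a multiple of $2\pi$ to $\varphi$, we can choose $t_1$ with $\varphi(t_1)$ arbitrarily close to $\varphi_*$ in $H^1$. The last two displays then show that $\varphi$ never leaves the neighborhood. They also show that $X_c$ converges and that $\varphi(t)\to\varphi_*$ in $H^1$. Proposition \ref{local} improves this to convergence in $C^\infty$.
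\end{proof}

\subsection{Interfaces of small area}

\begin{lemma}\label{nosteady}
There is a universal $A_0>0$ with the following property. If $A<A_0$, then for any $E_0$, no $Y\in\mc K$ satisfies
\begin{equation}\label{steady}
\kappa_{ss}+\frac12\kappa^3-\sigma_*\kappa+P=0
\end{equation}
with constants $\sigma_*$ and $P$.
\end{lemma}

\begin{proof}
All constants $C,c$ in this proof are universal. Suppose that $Y$ satisfies \eqref{steady}. Then $Y$ is analytic, and it is not a circle. As a limit of admissible curves, it has winding number $0$ or $1$ about each point outside its image. The set $\Omega$ where the winding number is $1$ has area $A$.

\emph{Step 1: symmetry.} By \eqref{force}, the vector $(\sigma_*-\frac12\kappa^2)\tau+\kappa_sn+P\mc R^{-1}Y$ is constant. If $P=0$, its normal component shows that $\kappa=\kappa_0+b\cdot Y$ for some constants $\kappa_0,b$. Then $0=\int\kappa n\,ds=Ab$, and $Y$ is a circle. So $P\ne0$. After a translation we have $\kappa_s=-PY\cdot\tau$, that is,
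\begin{equation}\label{radial}
\kappa=\kappa_0-\frac P2|Y|^2 .
\end{equation}

Call the zeros of $\kappa_s$ vertices. By uniqueness for \eqref{steady}, $\kappa$ is even about each vertex. So $Y$ is symmetric in the normal line there, and this line passes through the origin. Consequently there are $2k$ vertices for some $k\geq1$, equally spaced at distance $\ell=\pi/k$. Between consecutive vertices, $\kappa$ and $|Y|$ are strictly monotone and the tangent turns by $\ell$.

The normal lines at the vertices are thus $k$ axes of symmetry, at angles $\ell$ from each other, and $Y(s+2\ell)$ is $Y(s)$ rotated by $2\pi/k$. Choose the parameter so that $|Y|$ increases on $[0,\ell]$, from $r_0$ to $r_1$.

The arc $Y((0,\ell))$ cannot pass from one side of an axis to the other. At such a point $Y\cdot\tau\ne0$, so the arc and its mirror image would be graphs over the axis of functions $\pm f$, with $f$ changing sign. Every $C^1$-close curve would then intersect itself. Hence $Y([0,\ell])$ lies in a closed sector of angle $\ell$ between consecutive axes.

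If $k=1$, let $e$ be normal to the axis. The function $\kappa_s\,Y\cdot e$ then has one sign and is not identically zero. This contradicts $\int\kappa_sY\,ds=-\int\kappa\tau\,ds=0$. So $k\ge2$. If $r_0>0$, the winding number about the origin is congruent to $1$ modulo $k$, hence equal to $1$. In all cases, therefore, $\pi r_0^2\le A$.

\emph{Step 2: curvature bounds.} On $(0,\ell)$ we have $Y\cdot\tau>0$, and the polar angle varies by at most $\pi/2$. So $\theta$ stays in an interval of length $3\pi/2$. Since $\kappa$ changes sign at most once, $\int_0^\ell|\kappa|\,ds\le3\pi$. It follows that
\[
\ell=\big[(Y-Y(0))\cdot\tau\big]_0^\ell+\int_0^\ell\kappa\,(Y-Y(0))\cdot n\,ds\le(1+3\pi)(r_1-r_0+r_0\ell).
\]
If $A$ is small, so is $r_0$, and then $c\ell\le r_1-r_0\le\ell$. Let $K_0=\max|\kappa|$. By \eqref{radial} and the equivalence of norms on quadratic polynomials,
\[
3\pi\ge\int_{r_0}^{r_1}\Big|\kappa_0-\frac P2\varrho^2\Big|\,d\varrho\ge cK_0(r_1-r_0),\qquad\text{so}\qquad K_0\le\frac C\ell .
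\]

At $s=\ell$ the arc meets a side of the sector orthogonally. By the curvature bound, it therefore contains a point at distance at least $c\ell$ from that axis. Any point of the arc is within $r_1\sin\ell\le(r_0+\ell)\ell$ of the axis. Thus $r_0+\ell\ge c$. For small $A$ we conclude that $\ell\ge c$, $K_0\le C$ and $r_0\le r_1/2$.

\emph{Step 3: the area.} Since $r_0\le r_1/2$, \eqref{radial} gives $|\kappa_0|+|P|r_1^2\le CK_0\le C$. By Green's formula,
\[
2\pi=\int\kappa\,Y\cdot n\,ds=\int_\Omega\big(2\kappa_0-2P|z|^2\big)\,dz\le CA .
\]
This is impossible for small $A$.
\end{proof}

\begin{prop}\label{dissipation}
If $A<A_0$, then $D\ge c|X|_*^3$ for all $X\in\mc A$.
\end{prop}

\begin{proof}
Otherwise there is a sequence in $\mc A$ along which $D/|X|_*^3\to0$. Then $D\mc G\to0$. By Proposition \ref{tension}, along a subsequence $\sigma$ converges in $L^2$ to a constant $\sigma_*$. Testing \eqref{weak} with the field $w^n$ of Lemma \ref{extension} gives, uniformly in $\phi$,
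\begin{equation}\label{residual}
\Big|\int\Big(\kappa_{ss}+\frac12\kappa^3-\sigma\kappa\Big)\phi_s\,ds\Big|\le CD^{1/2}|X|_*^{-3/2}\norm{\phi}_{H^2}=o(1)\norm{\phi}_{H^2}.
\end{equation}
Take $\phi$ to be the mean-zero primitive of $\kappa-1$. With \eqref{KN}, this yields $\norm{\kappa_s}_{L^2}^2\le CN$. So $\kappa$ is bounded in $H^1$. A further subsequence converges to some $Y\in\mc K$, with curvatures converging uniformly. Passing to the limit in \eqref{residual} shows that $Y$ satisfies \eqref{steady}. This contradicts Lemma \ref{nosteady}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{longtime}]
The dichotomy follows from Proposition \ref{converge}.

Suppose that (ii) holds and that $E_0=E(X(t_0))$ is finite. Along some sequence of times, the centered curves converge to a curve $Y\in\mc K$ with $|Y|_*=0$. This is a non-injective $H^2$ immersion with rotation number one. By \cite[Theorem 1.4]{MMR}, the product of length and $\int\kappa^2\,ds$ is at least $C_{2T}$ for every such closed planar curve. Hence $4\pi E_0\ge4\pi E(Y)\geq C_{2T}$, which proves the energy criterion for (i).

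Finally, let $A<A_0$ and take $E_0=E(X(1))$. By Proposition \ref{dissipation} and \eqref{energy},
\[
\int_1^\infty|X(t)|_*^3\,dt\le C\int_1^\infty D\,dt\le CE_0 .
\]
This is \eqref{upper}, and it rules out (i).
\end{proof}

\end{document}
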